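\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Dif}{Dif}
\DeclareMathOperator{\arccosh}{arccosh}

\title{Quasi-Isometric Embeddings into\\ Right-Angled Hyperbolic Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which hyperbolic groups embed quasi-isometrically in a given thick right-angled Fuchsian building. Apart from the groups quasi-isometric to the building, they are exactly those whose boundary has topological dimension at most one and conformal dimension smaller than that of the building. In particular, this solves the embedding problem between Bourdon's buildings. We also show that right-angled hyperbolic buildings of dimension 3 and 4, with large enough thickness, receive every hyperbolic group whose boundary has dimension at most 2 and 3 respectively. The proofs reduce the problem to a weighted problem in the boundary of an apartment, as A.~Clais did for the combinatorial modulus.
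\end{abstract}

\section{Introduction}

\subsection{Starting point}

A quasi-isometric embedding between hyperbolic groups induces a quasisymmetric embedding between their boundaries. This gives two obstructions: the target boundary cannot have a smaller topological dimension, nor a smaller \emph{conformal dimension} in the sense of P.~Pansu \cite{Pa}. Existence theorems are much less precise. M.~Bonk and O.~Schramm embed every hyperbolic group in a real hyperbolic space of large dimension \cite{BS}. S.~Buyalo, A.~Dranishnikov and V.~Schroeder embed it in a product of $n+1$ trees, where $n$ is the dimension of the boundary \cite{BDS}. The first target increases the topological dimension of the boundary, and the second is not hyperbolic.

Right-angled Fuchsian buildings are a natural test for the two obstructions. Let $I_{p,q}$, with $p\geq5$ and $q\geq3$, be the building whose chambers are right-angled $p$-gons and in which each edge lies in $q$ chambers. Its boundary is a Menger curve, so it contains a topological copy of every compact metric space of dimension one. M.~Bourdon proved in \cite{Bo2} that
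\begin{equation}\label{eq:bourdon}
\Confdim(\partial I_{p,q})=Q_{p,q}:=1+\frac{\log(q-1)}{\arccosh\frac{p-2}{2}},
\end{equation}
and he treated variable thickness in \cite{Bo3}. Quasi-isometries between Fuchsian buildings are at bounded distance from isomorphisms, by work of M.~Bourdon and H.~Pajot \cite{BP2} and of X.~Xie \cite{Xie}. D.~Hume, J.~Mackay and R.~Tessera showed that even a coarse embedding of $I_{p,q}$ in $I_{p',q'}$ forces $Q_{p,q}\leq Q_{p',q'}$ \cite{HMT}; see \cite{HM} for recent obstructions of this kind. These results leave the converse open.

\begin{question}\label{qu}
Which hyperbolic groups embed quasi-isometrically in a given right-angled hyperbolic building? Are the two dimensions the only obstructions? In particular, when does $I_{p,q}$ embed in $I_{p',q'}$?
\end{question}

We do not know a printed source for the question in this exact form. To our knowledge, the only embeddings previously available between the $I_{p,q}$ come from sub-buildings and reflection subgroups. The rigidity of quasi-isometries might suggest that there are few others. The opposite is true.

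\subsection{Main results}

We answer Question \ref{qu} completely for buildings of dimension 2. All buildings in this article are locally finite and thick.

\begin{theo}[Theorem \ref{th:main}]\label{th:intro}
Let $\Delta$ be a right-angled Fuchsian building and $G$ a non-elementary hyperbolic group. Then $G$ embeds quasi-isometrically in $\Delta$ if and only if one of the following holds:
\begin{enumerate}[i)]
\item $\dim\partial G\leq1$ and $\Confdim(\partial G)<\Confdim(\partial\Delta)$,
\item $G$ is quasi-isometric to $\Delta$.
\end{enumerate}
\end{theo}

The condition $\dim\partial G\leq 1$ holds for every hyperbolic group with a finite two-dimensional classifying space. For the buildings themselves we obtain the following.

\begin{coro}[Corollary \ref{co:bourdon}]
The building $I_{p,q}$ embeds quasi-isometrically in $I_{p',q'}$ if and only if $Q_{p,q}<Q_{p',q'}$ or $(p,q)=(p',q')$.
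\end{coro}

For instance $I_{100,20}$ embeds in $I_{5,3}$, which embeds in $I_{6,4}$. The buildings $I_{5,3}$ and $I_{9,5}$ have the same conformal dimension, and neither embeds in the other.

In dimension 3 and 4 the boundaries are the Menger compacta of dimension 2 and 3 \cite{DO}. We prove a quasisymmetric form of their universality. Here the threshold is not claimed to be optimal.

\begin{theo}[Theorem \ref{th:high}]\label{th:introhigh}
Let $P$ be a compact right-angled polytope in $\Hy^{n+1}$, such as the dodecahedron ($n=2$) or the 120-cell ($n=3$). Let $\Delta$ be the building with chamber $P$ and constant thickness $q\geq3$. A non-elementary hyperbolic group $G$ embeds quasi-isometrically in $\Delta$ as soon as
\[\dim\partial G\leq n\qquad\text{and}\qquad\Confdim(\partial G)<n+\frac{\log(q-1)}{\diam P}.\]
\end{theo}

The guiding idea is due to A.~Clais \cite{Cl}. At each scale he regards the boundary of the building as the boundary of an apartment times a finite set, and he records the size of this set as a \emph{weight}. This turns the combinatorial modulus of the building into a weighted modulus in the apartment. We use the weights in the opposite direction. A suitable map to the apartment lifts to an embedding in the building when its fibers grow more slowly than the weights (Theorem \ref{th:lift}).

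Several other ideas are borrowed. J.~Cheeger and B.~Kleiner showed that Lipschitz light maps to $\R$ give embeddings in inverse limits of graphs \cite{CK}; see also \cite{Da}. There the inverse limit is built from the map, whereas here the target is prescribed. The construction of Section \ref{sec:proj} is a sum over scales in the manner of P.~Assouad \cite{As}, made random with the local lemma as in \cite{NN}. Its moment estimate imitates local nondeterminism \cite{Be}. The metric on the circle in Section \ref{sec:fuchs} is Bourdon's \cite{Bo2,Bo3}.

\subsection{Organization of the article}

Section \ref{sec:rem} collects the results that we quote, and Section \ref{sec:steps} outlines the proof. In Section \ref{sec:build} we describe the boundary of the building by labels on the walls of an apartment, and we define the weights. The two main steps are Theorem \ref{th:proj} in Section \ref{sec:proj} and Theorem \ref{th:lift} in Section \ref{sec:lift}. We apply them to Fuchsian buildings in Section \ref{sec:fuchs} and to dimensions 3 and 4 in Section \ref{sec:high}.

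\subsection{Terminology and notation}

Balls $B(x,r)$ are closed. An \emph{$r$-chain} is a finite sequence in which consecutive points are at distance at most $r$. The \emph{$r$-components} of a set $E$ are the classes of points joined by $r$-chains in $E$. A set is \emph{$r$-separated} if its distinct points are at distance at least $r$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. The letter $C$ denotes a constant that may change from line to line.

\section{Dimensions and quasisymmetric embeddings}\label{sec:rem}

In this section we fix the definitions and state the known results used later. General references are \cite{He,MT}.

An injective map $f$ between metric spaces is a \emph{quasisymmetric embedding} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[\frac{d(fx,fy)}{d(fx,fz)}\leq\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)\qquad\text{whenever }x\neq z.\]
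Two metrics on a set are \emph{quasisymmetric} if the identity is quasisymmetric.

Let $X$ be a compact metric space. Its \emph{Assouad dimension} $\dim_AX$ is the infimum of the $\alpha$ such that, for some $C$ and all $r\leq R$, every $r$-separated subset of a ball of radius $R$ has at most $C(R/r)^\alpha$ points. The space is \emph{doubling} if $\dim_AX<\infty$. We define $\Confdim(X)$ as the infimum of the Assouad dimensions of the metrics quasisymmetric to the given one. For the boundary of a non-elementary hyperbolic group it is finite and equals the usual Ahlfors-regular conformal dimension \cite[Chapter 14]{He}.

The \emph{Nagata dimension} $\dim_NX$ is at most $n$ if there is $c>0$ such that, for every $r>0$, the space $X$ is a union of $n+1$ sets whose $r$-components have diameter at most $cr$. A subset $\Lambda\subset X$ is \emph{porous} if there is $\epsilon>0$ such that every ball of radius $r\leq\diam X$ contains a ball of radius $\epsilon r$ disjoint from $\Lambda$.

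\begin{fact}\label{fa:known}
Let $G$ and $\Gamma$ be non-elementary hyperbolic groups, with visual metrics on their boundaries.
\begin{enumerate}[i)]
\item The Nagata dimension is a quasisymmetric invariant \cite{LS}, and $\dim_N\partial G=\dim\partial G$ \cite{BL}.
\item A quasi-isometric embedding $G\to\Gamma$ induces a quasisymmetric embedding $\partial G\to\partial\Gamma$. Conversely, if $\partial G$ embeds quasisymmetrically in $\partial\Gamma$, then $G$ embeds quasi-isometrically in $\Gamma$ (see \cite[Sections 6--8]{BS} and \cite[Theorem 11.3]{He}).
\item In a compact connected space, porosity is preserved by quasisymmetric changes of metric. A porous subset of an Ahlfors $Q$-regular compact space has Assouad dimension smaller than $Q$ \cite{JJ}.
\end{enumerate}
\end{fact}

We also need the Lov\'asz local lemma \cite[Chapter 5]{AS}.

\begin{fact}\label{fa:lll}
Consider finitely many events of probability at most $\mathsf p$, each determined by some members of a family of independent random variables. Assume that each event shares a variable with at most $D$ others and that $e\,\mathsf p\,(D+1)\leq1$. Then with positive probability none of the events occurs.
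\end{fact}

\section{Steps in the proof of Theorem \ref{th:intro}}\label{sec:steps}

The main task is to embed a compact space $X$ in $\partial\Delta$. Let $S$ be the boundary of an apartment.

\paragraph{The building as an apartment with weights.} A point of $\partial\Delta$ is a point $\xi\in S$ together with a label on each wall that separates $\xi$ from the base chamber. At scale $r$ only finitely many labels are visible, and the number of ways to choose them is the weight $q(\xi,r)$. Suppose that the weights grow at least like $r^{-s}$ for a metric that makes $S$ a round $n$-sphere.

\paragraph{Spreading $X$ over the apartment.} If $\dim_NX\leq n$ and $\Confdim(X)<n+s$, we construct a map $X\to S$ whose fibers are uniformly disconnected and grow with an exponent $\sigma<s$.

\paragraph{Lifting to the building.} There are then more labelings than pieces in a fiber. We use the labels to tell the pieces apart. Independent labels on all walls would not give the sharp threshold, since the pieces must be separated over every $\xi$ at once. We therefore let disjoint walls share their labels.

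\paragraph{Conclusion thanks to the extremal metric.} For $n=1$, the metric that is extremal for the weighted modulus gives $1+s=\Confdim(\partial\Delta)$. This proves that the conditions of Theorem \ref{th:intro} are sufficient. Their necessity follows from a porosity argument.

\section{Boundaries of right-angled hyperbolic buildings}\label{sec:build}

Here we set up the notation used in the rest of the article. Let $P$ be a compact right-angled polytope in $\Hy=\Hy^{n+1}$, with $n\geq1$. Let $F_i$, $i\in I$, be its codimension one faces, and $W$ the group generated by the reflections $s_i$ in these faces. Fix integers $q_i\geq3$ and set
\[\Gamma=\langle g_i,\ i\in I\mid g_i^{q_i}=1,\ g_ig_j=g_jg_i\text{ if }F_i\cap F_j\neq\emptyset\rangle .\]
The building $\Delta$ is obtained from $\Gamma\times P$ by identifying $(\gamma,y)$ with $(\gamma g_i,y)$ for $y\in F_i$. It is a proper $\mathrm{CAT}(-1)$ space on which $\Gamma$ acts geometrically \cite{Bo2,GP}. It is \emph{Fuchsian} if $n=1$.

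\subsection{Labelings of the walls}

Fix a point $o$ in the interior of $P$. We identify it with the corresponding point of the base chamber of $\Delta$. Let $\M$ be the set of walls of the tiling of $\Hy$ by the copies $wP$, $w\in W$. Each wall $M$ has a type $i\in I$, and we put $q_M=q_i$. Let $\ell_M(y)$ be the distance from $y\in\Hy$ to the closed half-space bounded by $M$ and containing $o$, and let
\[\M(y)=\{M\in\M:\ell_M(y)>0\}.\]
This is the set of walls separating $P$ from the tile closest to $P$ among those containing $y$. The number of walls meeting a ball of radius 1 is bounded by a constant $b_0$.

A \emph{labeling} is a function $c$ on $\M$ with $c(M)\in\{1,\dots,q_M-1\}$. For two labelings we write $\Dif(c,c')=\{M:c(M)\neq c'(M)\}$. If $w=s_{i_1}\cdots s_{i_k}$ is a reduced word whose gallery crosses the walls $M_1,\dots,M_k$, we set
\[\iota_c(w)=g_{i_1}^{c(M_1)}\cdots g_{i_k}^{c(M_k)}.\]
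In $W$ and in $\Gamma$, reduced expressions are unique up to commutations \cite{Gr}. Hence $\iota_c(w)$ is well defined, every element of $\Gamma$ has this form, and $\iota_c(w)$ determines $w$ and the labels $c(M_1),\dots,c(M_k)$. The map $\iota_c$ preserves adjacency and types, so it extends to a map $\iota_c:\Hy\to\Delta$. Forgetting the labels defines the retraction $\pi:\Delta\to\Hy$. Both maps are 1-Lipschitz and $\pi\circ\iota_c=\mathrm{id}$. So each $\iota_c$ is an isometric embedding, and $\pi$ preserves the distance to $o$.

\begin{lem}\label{le:labels}
For $y\in\Hy$ we have $\iota_c(y)=\iota_{c'}(y)$ if and only if $c=c'$ on $\M(y)$. Moreover
\[2\sup_{M\in\Dif(c,c')}\ell_M(y)\leq d_\Delta(\iota_c(y),\iota_{c'}(y))\leq2\sum_{M\in\Dif(c,c')}\ell_M(y).\]
\end{lem}

\begin{proof}
The tiles containing $y$ form a coset of a finite special subgroup of $W$. Let $w$ be its shortest element. Then $\iota_c(w)$ is the unique shortest element among the chambers containing $\iota_c(y)$. This gives the first assertion.

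Fix $M$ and consider the metric star made of $q_M-1$ half-lines. By the first assertion, there is a well defined map sending $\iota_c(y)$ to the point at height $\ell_M(y)$ on the half-line number $c(M)$. It is 1-Lipschitz on each chamber, hence on $\Delta$. This gives the lower bound.

If $c$ and $c'$ differ only at $M$, then $\iota_c$ and $\iota_{c'}$ agree at a point at distance $\ell_M(y)$ from $y$. The upper bound follows by changing the labels in the finite set $\M(y)$ one at a time.
\end{proof}

\subsection{Metrics on the boundary}

Let $S=\partial\Hy$, with the angular metric $\angle$ seen from $o$. For $\xi\in S$ let $\xi(t)$ be the ray from $o$ to $\xi$. Let $D_M\subset S$ be the open cap bounded by $\partial M$ on the side away from $o$. Thus $\xi\in D_M$ if and only if $M\in\M(\xi(t))$ for large $t$. By Lemma \ref{le:labels} and the uniqueness of geodesics, every ray from $o$ in $\Delta$ has the form $\iota_c(\xi(t))$. We denote its endpoint by $[\xi,c]$. It depends only on $\xi$ and on the labels of the walls with $\xi\in D_M$. We equip $\partial\Delta$ with the visual metric $d_o=e^{-(\cdot|\cdot)_o}$ \cite{Bo1}.

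We will use two facts of hyperbolic trigonometry. For $0<a<\pi/2$ define $T(a)$ by $e^{-T(a)}=\tan(a/2)$. The hyperplane orthogonal to the ray at $\xi(T(a))$ bounds the cap of center $\xi$ and radius $a$. Therefore
\begin{align}
\angle(\xi,S\setminus D_M)\geq a\ &\Longrightarrow\ \ell_M(\xi(t))\geq t-T(a)\quad\text{for all }t,\label{eq:trig1}\\
\angle(\xi,S\setminus D_M)\leq a\ &\Longrightarrow\ \ell_M(\xi(T(a)))\leq1.\label{eq:trig2}
\end{align}
For \eqref{eq:trig2}, take $\zeta\notin D_M$ with $\angle(\xi,\zeta)\leq a$. The function $\ell_M$ vanishes on the ray $[o,\zeta)$. The distance from $\xi(T(a))$ to this ray has hyperbolic sine at most $\sinh T(a)\sin a=\cos a$.

Now let $d$ be any metric on $S$ quasisymmetric to $\angle$. We put $u_M(\xi)=d(\xi,S\setminus D_M)$ and
\[\delta_d([\xi,c],[\xi',c'])=\max\Big\{d(\xi,\xi'),\ \sup_{M\in\Dif(c,c')}u_M(\xi)\Big\}.\]
This does not depend on the irrelevant labels, since $u_M(\xi)\leq d(\xi,\xi')$ when $\xi'\notin D_M$. As $S$ is connected, $u_M(\xi)\leq\diam D_M$.

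\begin{prop}\label{pr:metric}
There is a metric $\hat d$ on $\partial\Delta$, quasisymmetric to $d_o$, such that $\delta_d\leq\hat d\leq3\delta_d$.
\end{prop}

\begin{proof}
i) Define $\hat d$ like $\delta_d$, with $u_M(\xi)+u_M(\xi')$ in place of $u_M(\xi)$. Each $u_M$ is 1-Lipschitz. So $\delta_d\leq\hat d\leq3\delta_d$, and $\hat d$ is the supremum of $d(\xi,\xi')$ and of the distances between the points $(c(M),u_M(\xi))$ and $(c'(M),u_M(\xi'))$ in the stars. Hence $\hat d$ is a metric.

ii) We show that $d_o\asymp\delta_\angle$. First take $\xi=\xi'$ and let $a=\delta_\angle([\xi,c],[\xi,c'])$. If $a=0$ the two rays coincide. Otherwise the supremum defining $a$ is attained, and $a<\pi/2$. By \eqref{eq:trig2} and Lemma \ref{le:labels}, the two rays are at distance at most $2b_0$ at time $T(a)$. By \eqref{eq:trig1} and the same lemma, they are at distance at least $2(t-T(a))$ at time $t$. So their Gromov product lies between $T(a)-b_0$ and $T(a)$, and $d_o([\xi,c],[\xi,c'])\asymp a$.

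In general, since $\pi$ is 1-Lipschitz and preserves the distance to $o$,
\[d_o([\xi,c],[\xi',c'])\geq d_o([\xi,c'],[\xi',c'])\asymp\angle(\xi,\xi').\]
The claim follows from the triangle inequality through $[\xi,c']$.

iii) Let $\eta$ be a distortion function for the identity $(S,\angle)\to(S,d)$. For non-empty closed sets $E_1,E_2$ with $\xi\notin E_2$, we have
\[\frac{d(\xi,E_1)}{d(\xi,E_2)}\leq\eta\Big(\frac{\angle(\xi,E_1)}{\angle(\xi,E_2)}\Big).\]
Indeed, it is enough to use a $\angle$-nearest point of $E_1$ and a $d$-nearest point of $E_2$. For $z=[\xi,c]$, the number $\delta_d(z,z')$ is the largest distance from $\xi$ to a member of a family of closed sets, and this family does not depend on $d$. Consequently $\delta_d(z,z_1)/\delta_d(z,z_2)\leq\eta(\delta_\angle(z,z_1)/\delta_\angle(z,z_2))$. With i) and ii), this finishes the proof.
\end{proof}

The next lemma says that few large walls pass through a given ball.

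\begin{lem}\label{le:cross}
There is an integer $b$, depending on $d$, with the following property. For all $\xi\in S$ and $r>0$, at most $b$ walls $M$ are such that $\diam D_M\geq r/2$ and $B(\xi,r)$ meets both $D_M$ and $S\setminus D_M$.
\end{lem}

\begin{proof}
We may assume $r\leq2\diam S$. Choose $\zeta$ with $d(\xi,\zeta)=r/4$ and let $a=\angle(\xi,\zeta)$. By quasisymmetry, $B(\xi,r)$ lies in the cap of center $\xi$ and radius $Ca$. Let $M$ be as in the statement. This cap then contains a point $\omega\in\partial M$.

Pick $x\in D_M\cap B(\xi,r)$ and $x'\in D_M$ with $d(x,x')\geq r/5$. Quasisymmetry gives $a\leq\angle(x,\xi)+\angle(x,\zeta)\leq C\angle(x,x')$. So the point $\omega'\in\partial M$ opposite to $\omega$ satisfies $\angle(\omega,\omega')\geq a/C$. It follows that the geodesic $(\omega,\omega')\subset M$ passes within a uniform distance of $\xi(\log(\pi/a))$. Only boundedly many walls do so.
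\end{proof}

\subsection{Weights}

The following is the weight of \cite{Cl}, attached to a ball instead of a shadow.

\begin{defi}\label{de:adapted}
The \emph{weight} of $\xi\in S$ at scale $r>0$ is
\[q(\xi,r)=\prod_{M:\ u_M(\xi)>r}(q_M-1).\]
Let $s>0$. A metric $d$ on $S$, quasisymmetric to $\angle$, is \emph{$s$-adapted} if $(S,d)$ is isometric to the unit sphere of $\R^{n+1}$ with the chordal metric, and if there is $C$ such that
\[q(\xi,r)\geq C^{-1}(R/r)^s\,q(\xi,R)\qquad\text{for all }\xi\in S\text{ and }0<r\leq R\leq1.\]
\end{defi}

\section{Balanced maps to the boundary of an apartment}\label{sec:proj}

In this section we carry out the first main step. It does not involve the building.

\begin{defi}\label{de:bal}
Let $(X,\rho)$ be a compact doubling metric space and $\sigma>0$. A map $f$ from $X$ to a metric space is \emph{$\sigma$-balanced} if there is $L\geq1$ such that, for all points $x,y$ and all $0<r\leq R$:
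\begin{enumerate}[(B1)]
\item $f$ is $L$-Lipschitz,
\item the $r$-components of $f^{-1}(B(y,r))$ have diameter at most $Lr$,
\item $B(x,R)\cap f^{-1}(B(y,r))$ is covered by at most $L(R/r)^\sigma$ balls of radius $r$.
\end{enumerate}
\end{defi}

Conditions (B1) and (B2) say that $f$ is Lipschitz light in the sense of \cite{CK}.

\begin{theo}\label{th:proj}
Let $n\geq1$ and $s>0$. Let $X$ be a compact metric space with $\dim_NX\leq n$ and $\Confdim(X)<n+s$. Then there are a quasisymmetric metric $\rho$ on $X$, a number $\sigma<s$ and a $\sigma$-balanced map from $(X,\rho)$ to the unit sphere of $\R^{n+1}$.
\end{theo}

\begin{proof}
It is enough to find such a map to $\R^n$, which we equip with the supremum norm. We can then compose it with a bi-Lipschitz embedding of a large cube in the sphere.

Choose a quasisymmetric metric $d_X$ of Assouad dimension less than $n+s$ and diameter at most 1. Put $\rho=d_X^{1/\theta}$, where $\theta>1$ is so close to 1 that $\dim_A(X,\rho)<n+s$. Fix $\alpha$ and $\sigma$ with
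\[\max\{n,\dim_A(X,\rho)\}<\alpha<n+\sigma<n+s.\]
From now on distances refer to $\rho$. For $E\subset X$ let $\varphi_{E,r}=\max\{0,1-(\rho(\cdot,E)/r)^\theta\}$, with $\varphi_{\emptyset,r}=0$. Since $\rho^\theta$ is a metric,
\[|\varphi_{E,r}(x)-\varphi_{E,r}(x')|\leq(\rho(x,x')/r)^\theta.\]
We use the following remark twice. Let $\kappa\leq1/2$, and let $v_j$ be maps with $|v_j|\leq A\kappa^j$ and $|v_j(x)-v_j(x')|\leq A\kappa^j(\rho(x,x')/\kappa^j)^\theta$. Then any sum of distinct $v_j$ is $C(\theta)A$-Lipschitz. To see it, use the first bound for $\kappa^j\leq\rho(x,x')$ and the second for the other indices.

The map will be $f=g+h$. The term $g$ provides (B2) and the term $h$ provides (B3).

\medskip
i) \emph{The term $h$.} For $j\geq0$ let $Z_j$ be a maximal $2^{-j}$-separated subset of $X$. For $z\in Z_j$ let $\psi_{j,z}=\varphi_{B(z,2^{-j}),2^{-j}}$. This function equals 1 on $B(z,2^{-j})$ and vanishes outside $B(z,2^{1-j})$. Given coefficients $a_{j,z}\in[-1,1]^n$, set
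\[h=\sum_{j\geq1}h_j,\qquad h_j=2^{-j}\sum_{z\in Z_j}a_{j,z}\psi_{j,z}.\]
For fixed $j$ the supports have bounded overlap. So there is $H$, independent of the coefficients, such that $h$ and its partial sums are $H$-Lipschitz and $\sum_{j>J}|h_j|\leq H2^{-J}$ for all $J$.

\medskip
ii) \emph{The term $g$.} By Fact \ref{fa:known} i), there is $c$ such that for every $r$ we can cover $X$ by sets $E_0,\dots,E_n$ whose $3r$-components have diameter at most $3cr$. Write $\varphi_i=\varphi_{E_i,r}$ and $v_r=(\varphi_1-\varphi_0,\dots,\varphi_n-\varphi_0)$. With $D=3c+2$, the following holds.
\begin{center}\begin{minipage}{0.88\textwidth}
$(*)$ \emph{If $x_0,\dots,x_l$ is an $r$-chain with $|v_r(x_j)-v_r(x_0)|<1/2$ for all $j$, then $\rho(x_0,x_l)\leq Dr$.}
\end{minipage}\end{center}
Indeed, let $x_0\in E_i$ and $x_j\in E_{i'}$. The function $\varphi_i-\varphi_{i'}$ is non-negative at $x_0$, and it changes by less than 1 between $x_0$ and $x_j$. As $\varphi_{i'}(x_j)=1$, we get $\varphi_i(x_j)>0$. So every $x_j$ is within $r$ of a point of $E_i$, and these points form a $3r$-chain. This proves $(*)$.

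Let $A=8(2+H(D+1))$. Choose $\kappa\leq1/2$ so small that
\[2(D+1)^\theta\frac{\kappa^{\theta-1}}{1-\kappa^{\theta-1}}+\frac{2\kappa}{1-\kappa}\leq\frac18,\]
and set $g=A\sum_{k\geq0}\kappa^kv_{\kappa^k}$. Then $f=g+h$, as well as $g$ plus any partial sum of $h$, is $L_0$-Lipschitz, with $L_0$ independent of the coefficients. This gives (B1).

Let $r=\kappa^k$, and let $x_0,x_1,\dots$ be an $r$-chain in $f^{-1}(B(y,r))$. Suppose that it leaves $B(x_0,Dr)$, and stop it at the first point outside. All its points are then within $(D+1)r$ of $x_0$. Isolating the $k$-th term of $g$, we obtain
\[Ar\,|v_r(x_j)-v_r(x_0)|\leq2r+H(D+1)r+2A\sum_{l<k}\kappa^l\Big(\frac{(D+1)r}{\kappa^l}\Big)^\theta+2A\sum_{l>k}\kappa^l\leq\frac{Ar}4 .\]
This contradicts $(*)$. So (B2) holds for $r=\kappa^k$, hence for all $r$ with a larger constant. It holds for every choice of coefficients.

\medskip
iii) \emph{Choice of the coefficients.} Let $\lambda=2^{-N}$, where $N$ is a large integer. In this step the constants do not depend on $N$. Put $Y_k=Z_{kN}$, $f_k=g+\sum_{j\leq kN}h_j$ and $K=1+2L_0+H$. We choose the coefficients so that, for all $k\geq0$, $z\in Y_k$ and $y\in\R^n$,
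\begin{equation}\label{eq:count}
\#\{x\in Y_{k+1}\cap B(z,\lambda^k):|f_{k+1}(x)-y|\leq K\lambda^{k+1}\}\leq\lambda^{-\sigma}.
\end{equation}
Assume that $f_k$ has been fixed. Take the coefficients $a_{j,z'}$ with $kN<j\leq(k+1)N$ independent and uniform in $[-1,1]^n$. Fix $z\in Y_k$, and write $r=\lambda^{k+1}$ and $Y=Y_{k+1}\cap B(z,\lambda^k)$. For $y\in r\Z^n$, say that $x$ \emph{hits} $y$ if $|f_{k+1}(x)-y|\leq(K+1)r$. Let $n_y$ be the number of points of $Y$ that hit $y$. To get \eqref{eq:count} at $z$, it suffices that $n_y\leq\lambda^{-\sigma}$ for all $y\in r\Z^n$. The set $f_{k+1}(Y)$ lies within $(L_0+H)\lambda^k$ of $f_k(z)$. So only the points $y$ of a fixed set of cardinality at most $C\lambda^{-n}$ can be hit.

Let $x_1,\dots,x_m\in Y$. Put $t_1=\lambda^k$ and, for $i\geq2$,
\[t_i=\max\big\{r,\ \min\{\lambda^k,\rho(x_i,\{x_1,\dots,x_{i-1}\})\}\big\}.\]
We claim that
\begin{equation}\label{eq:hit}
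\mathbb P(x_1,\dots,x_m\text{ all hit }y)\leq\prod_{i=1}^m\big(8(K+1)r/t_i\big)^n.
\end{equation}
If $t_i<8r$, the $i$-th factor is larger than 1. Otherwise choose $j$ with $t_i/8<2^{-j}\leq t_i/4$, so that $kN<j\leq(k+1)N$. Choose $z'\in Z_j$ within $2^{-j}$ of $x_i$. The function $\psi_{j,z'}$ equals 1 at $x_i$ and vanishes at $x_1,\dots,x_{i-1}$. Condition on all the coefficients except $a_{j,z'}$. The values of $f_{k+1}$ at $x_1,\dots,x_{i-1}$ are then known, while $f_{k+1}(x_i)$ is uniform in a cube of side $2^{1-j}$. So $x_i$ hits $y$ with conditional probability at most the $i$-th factor. This proves \eqref{eq:hit} by induction.

A ball of radius $2^ur$ contains at most $C2^{u\alpha}$ points of $Y$. Hence, for fixed $x_1,\dots,x_{i-1}$,
\[\sum_{x_i\in Y}(r/t_i)^n\leq Ci\sum_{u=0}^{N+1}2^{u(\alpha-n)}\leq Ci\,\lambda^{n-\alpha}.\]
Summing \eqref{eq:hit} gives $\mathbb E(n_y^m)\leq m!\,(C\lambda^{n-\alpha})^m$. Fix $m$ with $m(\sigma+n-\alpha)\geq n+1$. By Markov's inequality and a union bound over $y$, the probability that some $n_y$ exceeds $\lambda^{-\sigma}$ is at most $C\lambda$.

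This event depends only on the coefficients $a_{j,z'}$ with $z'\in B(z,2\lambda^k)$. So it shares a variable with the events of boundedly many other points of $Y_k$. For $N$ large, independently of $k$, Fact \ref{fa:lll} provides coefficients for which \eqref{eq:count} holds at every $z\in Y_k$. We continue by induction on $k$.

\medskip
iv) \emph{Proof of} (B3). We may assume $R\leq1$. Take $k\leq l$ with $\lambda^{k+1}<R\leq\lambda^k$ and $\lambda^{l+1}<r\leq\lambda^l$. Given $x'\in B(x,R)\cap f^{-1}(B(y,r))$, choose $z_l\in Y_l$ within $\lambda^l$ of $x'$. Then choose successively $z_i\in Y_i$ within $\lambda^i$ of $z_{i+1}$, down to $i=k$. We have $\rho(x',z_i)\leq2\lambda^i$, and so
\[|f_i(z_i)-y|\leq H\lambda^i+2L_0\lambda^i+r\leq K\lambda^i.\]
There are boundedly many possibilities for $z_k$. By \eqref{eq:count}, there are at most $\lambda^{-\sigma}$ possibilities for $z_{i+1}$ once $z_i$ is known. So the set is covered by $C\lambda^{-\sigma(l-k)}$ balls of radius $\lambda^l$. As $X$ is doubling and $\lambda$ is now fixed, (B3) follows.
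\end{proof}

\section{From the boundary of an apartment to the boundary of the building}\label{sec:lift}

We return to the notation of Section \ref{sec:build} and carry out the second main step.

\begin{theo}\label{th:lift}
Let $d$ be an $s$-adapted metric on $S$, and let $f:(X,\rho)\to(S,d)$ be $\sigma$-balanced with $\sigma<s$. Then there are labelings $c_x$, $x\in X$, such that $F(x)=[f(x),c_x]$ is a bi-Lipschitz embedding of $(X,\rho)$ in $(\partial\Delta,\hat d)$.
\end{theo}

For the rest of the section we assume $\diam X\leq1$, and we identify $(S,d)$ with the unit sphere of $\R^{n+1}$. We fix an integer $m$ with
\begin{equation}\label{eq:m}
s\Big(1-\frac{n+1}m\Big)>\sigma .
\end{equation}
The number $\lambda\in(0,1/4)$ will be chosen at the end, and the constants do not depend on it. We write $r_k=\lambda^k$.

\subsection{Positions of the walls}

For $k\geq0$ and $1\leq i\leq m$, a wall $M$ has \emph{level} $(k,i)$ if
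\[r_k\lambda^{i/m}<\diam D_M\leq r_k\lambda^{(i-1)/m}.\]
Each level contains finitely many walls. List the walls of a given level and type by non-increasing diameter. The \emph{index} of $M$ is the least positive integer that is not the index of an earlier wall $M'$ of the list with $D_{M'}\cap D_M\neq\emptyset$. The \emph{position} of $M$ is the pair formed by its type and its index.

For $\xi\in S$, let $\M_{k,i}(\xi)$ be the set of walls of level $(k,i)$ with $u_M(\xi)>r_k\lambda^{i/m}$. Let $\mathcal P_{k,i}(\xi)$ be the set of their positions. The next lemma says that these walls carry all the weight, and that their positions depend very little on $\xi$.

\begin{lem}\label{le:pos}
For each level $(k,i)$ the following hold.
\begin{enumerate}[i)]
\item The walls of $\M_{k,i}(\xi)$ have distinct positions.
\item $\prod_{M\in\M_{k,i}(\xi)}(q_M-1)\geq C^{-1}\lambda^{-s/m}$.
\item As $\xi$ varies, the set $\mathcal P_{k,i}(\xi)$ takes at most $(C\log(1/\lambda))^C$ values.
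\end{enumerate}
\end{lem}

\begin{proof}
Write $r=r_k\lambda^{i/m}$ and $R=r_k\lambda^{(i-1)/m}$. Part i) holds because all the caps contain $\xi$.

A wall with $r<u_M(\xi)\leq R$ belongs to $\M_{k,i}(\xi)$ unless $\diam D_M>R$. By Lemma \ref{le:cross} there are at most $b$ exceptions. So the product in ii) is at least $C^{-1}q(\xi,r)/q(\xi,R)$, and we conclude by Definition \ref{de:adapted}.

For iii), fix a type. Let $N$ be the number of walls of this type and of level $(k,i)$ with $\xi\in D_M$. By Lemma \ref{le:cross}, at most $b$ caps containing $\xi$ have their diameter in a given interval $[t/2,t]$. Hence $N\leq b(1+\log_2(1/\lambda))$. Let $M$ be one of these $N$ walls, and consider the earlier caps that meet $D_M$. At most $N-1$ of them contain $\xi$. At most $b$ do not, by Lemma \ref{le:cross} applied to $B(\xi,\diam D_M)$. So the index of $M$ is at most $N+b$. By the same lemma, at most $b$ of the $N$ walls have $u_M(\xi)\leq r$. The indices of this type that occur in $\mathcal P_{k,i}(\xi)$ therefore form the set $\{1,\dots,N+b\}$ with at most $2b$ elements removed. There are at most $(C\log(1/\lambda))^{2b+1}$ such sets for each type.
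\end{proof}

\subsection{Pieces of the fibers}

The \emph{grid} of level $(k,i)$ is the partition of $\R^{n+1}$ into half-open cubes of side $3mr_k$ with vertices in
\[3ir_k(1,\dots,1)+3mr_k\Z^{n+1}.\]
We say that $i$ is \emph{good} for $(\xi,k)$ if the Euclidean ball of center $\xi$ and radius $r_k$ lies in one cube of this grid. For fixed $k$, parallel hyperplanes of these $m$ grids are at least $3r_k$ apart. Each coordinate of $\xi$ thus excludes at most one value of $i$, and at least $m-n-1$ values are good.

A \emph{piece} of level $(k,i)$ is an $r_k$-component of $f^{-1}(J)$, where $J$ is a cube of the grid of level $(k,i)$. We say that it lies \emph{over} $J$. Pieces of different levels are regarded as different. The pieces of a given level form a finite partition of $X$. They have two properties.
\begin{itemize}
\item By (B2), their diameter is at most $L_1r_k$, where $L_1=3m\sqrt{n+1}\,L$.
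\item Points in different pieces over the same cube are at distance more than $r_k$.
\end{itemize}
By (B1), the second property and the doubling condition, a ball of radius $Cr_k$ meets a bounded number of pieces of levels $(k,1),\dots,(k,m)$.

\subsection{Choice of the labels}

\begin{proof}[Proof of Theorem \ref{th:lift}]
To each piece $U$ of level $(k,i)$ we will attach a \emph{word} $\omega_U$. This is a function on the positions of the walls of level $(k,i)$, which takes values in $\{1,\dots,q_j-1\}$ at positions of type $j$. The words define $c_x$ as follows. Let $M$ have level $(k,i)$, and let $U$ be the piece of this level containing $x$, lying over the cube $J$. If $D_M\subset J$, then $c_x(M)$ is the value of $\omega_U$ at the position of $M$. In all other cases, including $\diam D_M>1$, we put $c_x(M)=1$.

\medskip
i) \emph{Upper bound.} For any choice of words, $\delta_d(F(x),F(x'))\leq L\rho(x,x')$. Indeed, suppose that $c_x(M)\neq c_{x'}(M)$ and $u_M(f(x))>L\rho(x,x')$. Then $f(x)$ and $f(x')$ belong to $D_M$. One of the two labels is not 1, so $M$ has a level $(k,i)$ and $D_M$ lies in a cube $J$ of this level. Both labels are then read from pieces over $J$, and these pieces must differ. Hence $\rho(x,x')>r_k\geq\diam D_M\geq u_M(f(x))$, a contradiction.

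\medskip
ii) \emph{Reduction of the lower bound.} Let $x\neq x'$, and let $k\geq1$ be such that
\[L_1r_k<\rho(x,x')\leq L_1r_{k-1}.\]
It suffices to obtain $\delta_d(F(x),F(x'))\geq r_{k+1}$, because $r_{k+1}\geq\lambda^2\rho(x,x')/L_1$. This is clear if $d(f(x),f(x'))>r_k$. Otherwise we call the pair \emph{$k$-critical}.

Let $(x,x')$ be $k$-critical, let $\xi=f(x)$, and let $i$ be good for $(\xi,k)$. The points $f(x)$, $f(x')$ and all the caps $D_M$ with $M\in\M_{k,i}(\xi)$ lie in one cube of level $(k,i)$. The pieces $U_i\ni x$ and $U'_i\ni x'$ over this cube are distinct, since $\rho(x,x')>L_1r_k$. If $\omega_{U_i}$ and $\omega_{U_i'}$ differ somewhere on $\mathcal P_{k,i}(\xi)$, then some $M\in\Dif(c_x,c_{x'})$ has $u_M(\xi)>r_{k+1}$, and we are done. So we only have to avoid, for each $k$-critical pair, the event
\begin{equation}\label{eq:bad}
\omega_{U_i}=\omega_{U_i'}\text{ on }\mathcal P_{k,i}(\xi)\qquad\text{for all good }i.
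\end{equation}

iii) \emph{Choice of the words.} Different values of $k$ involve different words, so we fix $k$. Take the words of levels $(k,1),\dots,(k,m)$ independent and uniform. By Lemma \ref{le:pos} i) and ii), the event \eqref{eq:bad} has probability at most
\[\mathsf p=C\lambda^{s(m-n-1)/m}.\]
It is determined by the set of good $i$ and by the triples $(U_i,U_i',\mathcal P_{k,i}(\xi))$. In particular there are finitely many such events, and each involves at most $2m$ words.

We count the events that involve a given piece $U$. Fix $x_0\in U$. One point of the critical pair lies in $U\subset B(x_0,L_1r_k)$, so there are boundedly many choices for its pieces. The other point lies in
\[B(x_0,2L_1r_{k-1})\cap f^{-1}\big(B(f(x_0),2L_1r_k)\big).\]
By (B3), this set is covered by $L\lambda^{-\sigma}$ balls of radius $2L_1r_k$. So there are at most $C\lambda^{-\sigma}$ choices for the pieces of the other point. With Lemma \ref{le:pos} iii), each event shares a word with at most
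\[D=C\lambda^{-\sigma}(C\log(1/\lambda))^C\]
other events. By \eqref{eq:m}, the bound for $\mathsf p(D+1)$ tends to 0 with $\lambda$, uniformly in $k$. For $\lambda$ small enough, Fact \ref{fa:lll} gives words that avoid all the events \eqref{eq:bad}.

Thus $\delta_d(F(x),F(x'))\asymp\rho(x,x')$, and Proposition \ref{pr:metric} concludes.
\end{proof}

Theorems \ref{th:proj} and \ref{th:lift}, with Proposition \ref{pr:metric}, give the following criterion.

\begin{coro}\label{co:crit}
Assume that $S$ admits an $s$-adapted metric. Then every compact metric space $X$ with $\dim_NX\leq n$ and $\Confdim(X)<n+s$ embeds quasisymmetrically in $\partial\Delta$.
\end{coro}

\section{Application to Fuchsian buildings}\label{sec:fuchs}

In this section $n=1$, and the thickness need not be constant. For $w\in W$ let $q(w)$ be the number of chambers that retract to $wP$. It is the product of the $q_M-1$ over the walls separating $wP$ from $P$. Let
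\[\tau=\inf\Big\{t>0:\sum_{w\in W}q(w)^{-t}<\infty\Big\}.\]

\subsection{The extremal metric}

The right metric is suggested by the weighted modulus of \cite{Cl}. For an arc cut into subarcs $w$, the minimum of $\sum q(w)x_w^p$ under the condition $\sum x_w=1$ is reached when $x_w$ is proportional to $q(w)^{-1/(p-1)}$. At the critical exponent $p=1+1/\tau$, this gives the subarc $w$ the length $q(w)^{-\tau}$. The next proposition, essentially due to Bourdon \cite{Bo2,Bo3}, realizes these lengths.

\begin{prop}\label{pr:circle}
The circle $S$ admits a $(1/\tau)$-adapted metric $d$ such that $(\partial\Delta,\hat d)$ is Ahlfors $(1+1/\tau)$-regular.
\end{prop}

\begin{proof}
Give the edges of type $i$ in the Cayley graph of $W$ the length $\log(q_i-1)>0$. This graph is quasi-isometric to $\Hy$. The distance from $e$ to $w$ is $\log q(w)$, so the critical exponent of $W$ is $\tau$. Denote its Gromov product at $e$ by $(\cdot|\cdot)$. Let $d_q\asymp e^{-\epsilon(\cdot|\cdot)}$ be a visual metric on its boundary $S$; it is quasisymmetric to $\angle$. By M.~Coornaert's theorem \cite{Co}, there is a probability measure $\nu$ on $S$ that gives mass $\asymp r^{\tau/\epsilon}$ to each $d_q$-ball of radius $r\leq\diam S$.

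By quasisymmetry, the shorter angular arc between $\xi$ and $\xi'$ contains, and is contained in, $d_q$-balls of radius $\asymp d_q(\xi,\xi')$. The measure of the longer arc is bounded below. Let $d$ be the pull-back of the chordal metric by a homeomorphism from $S$ to the unit circle that sends $\nu$ to the normalized length. Then
\[d(\xi,\xi')\asymp d_q(\xi,\xi')^{\tau/\epsilon}\asymp e^{-\tau(\xi|\xi')},\]
and $d$ is quasisymmetric to $\angle$.

The Gromov product of $w,w'\in W$ is the sum of the $\log(q_M-1)$ over the walls separating $P$ from both $wP$ and $w'P$. Passing to the limit along the rays $\xi(t)$ and $\xi'(t)$, we get
\[e^{(\xi|\xi')}\asymp\prod_{M:\ \xi,\xi'\in D_M}(q_M-1).\]
Given $0<r\leq2$, take $\xi'$ with $d(\xi,\xi')=r$. Every wall with $u_M(\xi)>r$ occurs in this product. By Lemma \ref{le:cross}, at most $b$ other walls occur. Hence $q(\xi,r)\asymp r^{-1/\tau}$, and $d$ is $(1/\tau)$-adapted.

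Finally, let $\mu$ be the image in $\partial\Delta$ of the product of $\nu$ with the uniform measure on labelings. We have $\delta_d([\xi,c],[\xi',c'])\leq r$ if and only if $d(\xi,\xi')\leq r$ and $c'=c$ on the walls with $u_M(\xi)>r$. This set has measure $\nu(B(\xi,r))/q(\xi,r)\asymp r^{1+1/\tau}$.
\end{proof}

\begin{theo}\label{th:bdry}
Let $\Delta$ be a right-angled Fuchsian building. Every compact metric space $X$ with $\dim_NX\leq1$ and $\Confdim(X)<\Confdim(\partial\Delta)$ embeds quasisymmetrically in $\partial\Delta$.
\end{theo}

\begin{proof}
By Proposition \ref{pr:circle}, $\Confdim(\partial\Delta)\leq1+1/\tau$. Apply Corollary \ref{co:crit} with $s=1/\tau$.
\end{proof}

\begin{rem}\label{re:value}
We also recover Bourdon's equality $\Confdim(\partial\Delta)=1+1/\tau$. Let $E$ be a self-similar Cantor set of dimension $t<1/\tau$. The product $[0,1]\times E$ has Nagata dimension 1 and conformal dimension $1+t$ \cite[Section 4.1]{MT}. By Corollary \ref{co:crit} it embeds quasisymmetrically in $\partial\Delta$.
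\end{rem}

\subsection{Classification of the groups that embed}

\begin{theo}\label{th:main}
Let $\Delta$ be a right-angled Fuchsian building and $G$ a non-elementary hyperbolic group. Then $G$ embeds quasi-isometrically in $\Delta$ if and only if either $G$ is quasi-isometric to $\Delta$, or $\dim\partial G\leq1$ and $\Confdim(\partial G)<\Confdim(\partial\Delta)$.
\end{theo}

\begin{proof}
The conditions are sufficient by Theorem \ref{th:bdry} and Fact \ref{fa:known} i) and ii).

Conversely, let $\phi:G\to\Delta$ be a quasi-isometric embedding, and let $\Lambda\subset\partial\Delta$ be the image of $\partial G$. As $\partial\Delta$ is a Menger curve \cite{Bo2,DO}, we have $\dim\partial G\leq1$. If $\Lambda$ is porous, then Fact \ref{fa:known} iii), Proposition \ref{pr:circle} and Remark \ref{re:value} give
\[\Confdim(\partial G)\leq\dim_A(\Lambda,\hat d)<1+1/\tau=\Confdim(\partial\Delta).\]

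Assume that $\Lambda$ is not porous for $d_o$. For each $j\geq16$ there is a ball $B(z_j,r_j)$, with $r_j\leq1$, such that every point of $B(z_j,r_j/2)$ is within $r_j/j$ of $\Lambda$. Put $t_j=\log(1/r_j)+\frac12\log j$ and $R_j=\frac14\log j$. Let $y_j$ be the point at distance $t_j$ from $o$ on the ray $[o,z_j)$.

Any $y\in B(y_j,R_j)$ lies on a ray $[o,z)$, and $(z|z_j)_o\geq(y|y_j)_o\geq t_j-R_j$. So $z\in B(z_j,r_j/2)$, and there is $z'\in\Lambda$ with
\[(z|z')_o\geq\log(j/r_j)\geq d_\Delta(o,y).\]
Hence $y$ is at a uniform distance from the ray $[o,z')$. By the Morse lemma, this ray is at a uniform distance from $\phi(G)$. So there is $C$ such that the $C$-neighborhood of $\phi(G)$ contains all the balls $B(y_j,R_j)$.

Choose $a_j\in G$ with $d_\Delta(\phi(a_j),y_j)\leq C$, and $\gamma_j\in\Gamma$ with $\gamma_j\phi(a_j)$ in the base chamber. The maps $\phi_j(a)=\gamma_j\phi(a_ja)$ are quasi-isometric embeddings with the same constants, and $\phi_j(e)$ is bounded. A subsequence converges pointwise to a quasi-isometric embedding $\phi_\infty$. Given $y\in\Delta$, for large $j$ there is $a\in G$ with $d_\Delta(\phi_j(a),y)\leq C$, and $a$ lies in a finite set independent of $j$. So the image of $\phi_\infty$ is $C$-dense, and $G$ is quasi-isometric to $\Delta$.
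\end{proof}

\begin{coro}\label{co:bourdon}
A right-angled Fuchsian building $\Delta$ embeds quasi-isometrically in another one $\Delta'$ if and only if $\Confdim(\partial\Delta)<\Confdim(\partial\Delta')$ or the two buildings are isomorphic.
\end{coro}

\begin{proof}
Apply Theorem \ref{th:main} to the graph product acting on $\Delta$. Quasi-isometric Fuchsian buildings are isomorphic \cite{BP2,Xie}.
\end{proof}

Together with \cite{HMT}, this shows that for $Q_{p,q}\neq Q_{p',q'}$ the building $I_{p,q}$ embeds coarsely in $I_{p',q'}$ exactly when $Q_{p,q}<Q_{p',q'}$. Since the numbers \eqref{eq:bourdon} are dense in $(1,\infty)$, Theorem \ref{th:bdry} also gives a new description of the conformal dimension.

\begin{coro}
Let $X$ be a compact doubling metric space with $\dim_NX\leq1$ and $\Confdim(X)\geq1$. Then
\[\Confdim(X)=\inf\{Q_{p,q}:X\text{ embeds quasisymmetrically in }\partial I_{p,q}\}.\]
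\end{coro}

The boundary of $I_{p,q}$ is a $Q_{p,q}$-Loewner space \cite{BP1}. So such a space $X$ embeds quasisymmetrically in Loewner spaces of dimension arbitrarily close to $\Confdim(X)$.

\section{Right-angled buildings of dimension 3 and 4}\label{sec:high}

In higher dimension we do not know an extremal metric on $S$, and we use the round one. Here $n$ is arbitrary, although compact right-angled polytopes exist only for $n\leq3$. We put $q=\min_iq_i$.

\begin{prop}\label{pr:round}
The chordal metric on $S$, seen from $o$, is $s$-adapted for $s=\log(q-1)/\diam P$.
\end{prop}

\begin{proof}
Let $\xi\in S$ and $0<a<a'<\pi/2$. If $\M(\xi(t))=\M(\xi(t'))$, then $\xi(t)$ and $\xi(t')$ lie in a common tile, so $|t-t'|\leq\diam P$. Hence the set $\M(\xi(T(a)))\setminus\M(\xi(T(a')))$ contains at least
\[\frac{T(a)-T(a')}{\diam P}-1\geq\frac{\log(a'/a)}{\diam P}-1\]
walls. By \eqref{eq:trig1}, they all satisfy $\angle(\xi,S\setminus D_M)\leq a'$. By \eqref{eq:trig2}, at most $b_0$ of them satisfy $\angle(\xi,S\setminus D_M)\leq a$.

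Apply this to the angles $a$ and $a'$ that correspond to chords $r<R\leq1$. Then $a'/a\geq R/r$, and we get $q(\xi,r)\geq C^{-1}(R/r)^sq(\xi,R)$.
\end{proof}

\begin{theo}\label{th:high}
Every compact metric space $X$ with
\[\dim_NX\leq n\qquad\text{and}\qquad\Confdim(X)<n+\frac{\log(q-1)}{\diam P}\]
embeds quasisymmetrically in $\partial\Delta$. A non-elementary hyperbolic group $G$ embeds quasi-isometrically in $\Delta$ if $\dim\partial G\leq n$ and $\Confdim(\partial G)$ satisfies the same bound.
\end{theo}

\begin{proof}
Combine Proposition \ref{pr:round}, Corollary \ref{co:crit} and Fact \ref{fa:known} i) and ii).
\end{proof}

As $\dim\partial\Delta=n$ by \cite{DO}, we obtain the following characterization.

\begin{coro}
Let $P$ be the right-angled dodecahedron ($n=2$) or the right-angled 120-cell ($n=3$). A non-elementary hyperbolic group $G$ satisfies $\dim\partial G\leq n$ if and only if it embeds quasi-isometrically in the building with chamber $P$ and constant thickness $q$ for all large $q$.
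\end{coro}

\begin{rem}
We do not know whether the bound in Theorem \ref{th:high} can be replaced by $\Confdim(\partial\Delta)$ when $n=2$ or $3$.
\end{rem}

\end{document}
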